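# Critical Behavior of Two-Dimensional Charge Density Waves Below Threshold: Exact Exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** The static critical exponents of a pinned charge density wave are derived rigorously for the two-dimensional Fukuyama-Lee-Rice model, with cosine pinning of any strength. Up to powers of logarithms, the threshold field of an $L\times L$ sample fluctuates by $1/L$, and the width and polarization at threshold are of order $L$. In the infinite system the polarization diverges as the inverse of the distance to threshold. Thus $\nu_T=1$, $\rho=1$ and $\gamma=2$, as predicted by the renormalization group. The same exponents hold for every Lipschitz periodic pinning force with a single minimum per period. The main tool is a concentration inequality that uses only no-passing and periodicity.

## I. Introduction

A charge density wave (CDW) in a dirty conductor is an elastic medium held in place by impurities. It slides only when the driving field exceeds a threshold. As that threshold is approached from below, ever larger regions advance before being caught, and the polarization diverges. In a finite sample the threshold itself depends on the impurity configuration.

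Middleton and Fisher [1] measured the exponents governing these effects, concentrating on two dimensions. Their values have since been predicted by the renormalization group but, to our knowledge, have not been proved. In this paper we prove them for the model that was simulated.

### A. Model

We measure phases in units of the period. The Fukuyama-Lee-Rice equation of motion [2] on the square lattice is

$$\dot\varphi_x=\Delta\varphi_x+p(\varphi_x-\beta_x)+F, \tag{1.1}$$

where $\Delta$ is the lattice Laplacian and the $\beta_x$ are independent and uniform modulo 1. The model of Ref. [1] has $p(s)=(h/2\pi)\sin2\pi s$ with $h>0$. We allow any Lipschitz function $p$ of period 1 with a single minimum per period. That last condition is needed only for the lower bounds.

A configuration is a *supersolution* if the right side of Eq. (1.1) is nowhere positive. On the $L\times L$ torus, the threshold $F_T$ is the largest field admitting a supersolution. Equivalently, it is the largest field admitting a stationary state (Sec. II B). Its standard deviation is $\Delta F_T(L)$.

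Let $u^F$ be the least nonnegative supersolution, with $u^F=\infty$ if there is none. By the no-passing rule [1], raising the field from a stationary state $\varphi^{\rm init}$ produces the least supersolution above that state. This differs from $u^F$ by at most $\max|\varphi^{\rm init}|+1$, so $u^F$ describes the irreversible approach to threshold from a flat start.

On the infinite lattice the polarization is $P(F)=E\,u^F_0$, where $E$ is the disorder average. On the torus, $P_T$ is the spatial mean of $u^{F_T}$, and the width $W_T$ is its maximum minus its minimum.

### B. Results for the threshold field and the polarization

Throughout, $c$ and $C$ are positive constants depending only on $p$. *There is a number $F_c$ such that, for all large $L$ and all small $f>0$,*

$$\frac cL\le\Delta F_T(L)\le\frac{C\log^6L}{L},\qquad |EF_T-F_c|\le\frac{C\log^6L}{L}, \tag{1.2}$$

$$\frac{cL}{\log^{36}L}\le EP_T,\ EW_T\le CL\log^6L, \tag{1.3}$$

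$$\frac{c}{f\log^{30}(1/f)}\le P(F_c-f)\le\frac{C\log^{12}(1/f)}{f}. \tag{1.4}$$

*Moreover, $P(F)=\infty$ for $F>F_c$.*

The exponents are defined by $\Delta F_T\sim L^{-1/\nu_T}$, $P_T\sim L^\rho$ and $P\sim f^{1-\gamma}$. Table I compares them with the simulations. The powers of the logarithms have not been optimized.

**Table I.** Exponents of the cosine model in $d=2$.

| Exponent | Quantity | Simulation [1], $h=5$ | This paper, all $h>0$ |
|---|---|---|---|
| $\nu_T$ | Threshold distribution | $1.01\pm0.03$ | 1 |
| $\rho$ | Width and polarization at threshold | $0.8\pm0.2$ | 1 |
| $\gamma$ | Polarization below threshold | $1.8\pm0.15$ | 2 |

### C. Related models and earlier work

Narayan and Middleton [3] predicted $\nu=2/d$ and $\gamma=4/d$ by a renormalization group argument, assuming the absence of singular corrections. They also simulated an automaton closely related to the abelian sandpile. Later field theory treats the random force responsible for these exponents and the distribution of thresholds [4].

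The closest rigorous work known to us is that of Kaspar and Mungan [5], who solve a one-dimensional strong-pinning model exactly. Rigorous work on planar sandpiles, including the recent proof that avalanches are finite [6], relies largely on spanning trees. No such representation is known for a cosine potential, and we use none.

The bound $\nu\ge2/d$ of Chayes, Chayes, Fisher and Spencer [7] requires a parameter of the disorder distribution that moves the threshold. With uniform strengths and uniform phases there is no obvious one. In Sec. V the density of certain rare regions plays this role.

## II. Analytic bounds

We write $\|y\|=\max(|y_1|,|y_2|)$ and $\bar p=\max|p|$. The *box* $B_\ell(x)$ is the set $\|y-x\|<\ell/2$, and its *central square* is $\|y-x\|\le\ell/4$. Sides of boxes are always powers of two. We set

$$\delta_\ell=\ell\log^6\ell,\qquad \epsilon_\ell=C\exp(-c\log^{3/2}\ell).$$

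An event of probability at most $\epsilon_\ell$ is *negligible*. A union of polynomially many negligible events is negligible.

For a finite set $D$, let $\partial D$ be its outer boundary. Let $H_Db$ be the harmonic extension of boundary values $b$, let $G_D$ be the Dirichlet inverse of $-\Delta$, and put $\tau_D=G_D1$. We use the following standard estimates [8].

- In a box of side $\ell$, $G_D\le C\log\ell$ and $\tau_D\le C\ell^2$. On the central square, $\tau_D\ge c\ell^2$.
- $G_D(y,y')$ is of order one when the two sites are at distances of order $\ell$ from each other and from the boundary.
- If $|w|\le a$ and $|\Delta w|\le a'$ in the box, then first differences of $w$ at distance of order $\ell$ from the boundary are at most $C(a/\ell+a'\ell)$. If $a'=0$, second differences there are at most $Ca/\ell^2$.
- The potential kernel of $\mathbb Z^2$ has second differences $O((1+|y|)^{-2})$.

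### A. Least supersolutions

Consider supersolutions on $D$ with boundary values $b$ and a site-dependent field $g$. All of them lie above $H_Db+G_D(g-\bar p)$, and $H_Db+G_D(g+\bar p)$ is one of them. By continuity of $p$, their pointwise infimum is again a supersolution. It is stationary, since otherwise one phase could be lowered. We denote it by $\varphi^D_\beta[b,g]$ and call it *minimal* on $D$. It obeys four rules.

(a) *Comparison.* It lies below every supersolution with field at least $g$ and boundary values at least $b$.

(b) *Restriction.* It is minimal on every subset of $D$, given its own boundary values there. Otherwise a lower supersolution could be pasted in.

(c) *Periodicity.* Adding an integer-valued affine function to $b$ adds the same function to the solution. With (a), this shows that changing $b$ by at most $a$ changes the solution by at most $a+1$.

(d) *Tilt.* For any function $q$,

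$$\varphi^D_{\beta+q}[b+q,\,g-\Delta q]=\varphi^D_\beta[b,g]+q. \tag{2.1}$$

For nonrandom $q$, the phases $\beta+q$ and $\beta$ have the same law. For nonrandom $b$ and $g$ this gives the statistical tilt symmetry [9]:

$$\varphi^D[b,g]\overset{\rm law}{=}\varphi^D[0,0]+H_Db+G_Dg. \tag{2.2}$$

### B. Consequences for the threshold

Supersolutions can be glued by taking minima, as in Ref. [10]. The minimum of several functions is a supersolution at $x$ if it is attained there by a function that is a supersolution at $x$. In particular, *if every site of the torus lies in a box $B$ for which $\varphi^B[0,F]$ is negative at that site, then $F_T\ge F$.*

Supersolutions on the torus at bounded fields have bounded width. The maximum defining $F_T$ is therefore attained, by compactness.

*Every supersolution at $F_T$ is stationary, and is minimal on every proper subset of the torus.* Indeed, suppose that the inequality is strict at one site. Lowering that phase slightly keeps it strict there and makes it strict at the neighbors. Repeating this makes it strict everywhere, so the field could be raised, which is impossible. This proves stationarity. If minimality failed, pasting in a lower supersolution would create a strict inequality at an adjacent site.

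Finally, $|F_T|\le\bar p$ and $W_T\le CL^2$ in every sample. Also $0\le\min u^{F_T}<1$, so $P_T\le W_T+1$.

## III. Concentration from periodicity

In this section $L$ is a power of two, $\Lambda$ is the set of sites in $(-4L,5L)^2$, and $G=G_\Lambda$. A *source* is a function $v$ on $\Lambda$, and its mass is $|v|=\sum_y|v_y|$.

*Let $M$ be a bounded measurable function of the phases $\beta_x$ modulo 1, $x\in[0,L]^2$. Suppose that*

$$M(\beta-Gv)\ge M(\beta)-|v|\qquad\text{for all }\beta\text{ and all }v\ge0. \tag{3.1}$$

*Then, for all $t>0$,*

$$\Pr\big(|M-EM|>tL\log^{7/2}L\big)\le Ce^{-ct}. \tag{3.2}$$

The hypothesis is one-sided, so it allows large avalanches. The compensating fact is that a source with an integer-valued potential has no effect at all. This lets us trade a line of force for a surrounding ring of comparable mass. We then average over the disorder from large scales to small ones, and show that each scale contributes a variance of order $L^2$, up to logarithms.

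### A. Superadditivity of the response

Put $U_0=e^{\lambda M}$ with $0<\lambda\le c/L$, and let $\kappa=\lambda^2EU_0^2$. Let $U$ be any average of translates of $U_0$ in $\beta$. Then $EU^2\le EU_0^2$, and $U(\beta-Gv)\ge e^{-\lambda|v|}U(\beta)$ for $v\ge0$.

Let $S(n)$ be the squared modulus of the Fourier coefficient of $U$ at the integer vector $n$, which is supported in $[0,L]^2$. Define

$$\psi(v)=E[U(\beta-Gv)-U(\beta)]^2=4\sum_nS(n)\sin^2\big(\pi\langle Gn,v\rangle\big),$$

and $\Psi(v)=\psi(v)+\kappa|v|^2$. Both $\sqrt\psi$ and $\sqrt\Psi$ obey the triangle inequality, and further averaging of $U$ can only decrease them. Also, $\psi(v)=\psi(v')$ whenever $G(v-v')$ is integer valued.

We claim that

$$\sum_i\Psi(v_i)\le C\Psi(v)\qquad\text{if }v_i\ge0,\quad\sum_iv_i\le v,\quad\lambda|v|\le1. \tag{3.3}$$

All sources to which this is applied have mass $O(L)$, so the last condition holds.

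To prove the claim, add a term so that $\sum_{i=1}^mv_i=v$. Put $U_i=U(\beta-G(v_1+\dots+v_i))$ for $1\le i\le m$, and set $V_0=U(\beta)$ and $V_i=e^{\lambda(|v_1|+\dots+|v_i|)}U_i$. The sequence $V_i$ is nondecreasing, so

$$\sum_i(V_i-V_{i-1})^2\le(V_m-V_0)^2.$$

The $i$th increment of $U$ along this path is, in modulus, at most $V_i-V_{i-1}$ plus $\lambda|v_i|$ times the preceding value of $U$. In addition, $V_m-V_0\le e|U_m-V_0|+e\lambda|v|V_0$. Squaring and averaging gives Eq. (3.3).

### B. Integer ridges

For a power of two $\ell\le L$, tile $[-L,2L]^2$ by closed squares $K$ of side $\ell$, called cells. A *chord* of $K$ is its set of sites on a line $\sigma(y)=\sigma_0\in\mathbb Z$, where $\sigma(y)$ is one of $y_1$, $y_2$, $y_1-y_2$. Define

$$\mathcal D_\ell(U)=\sum_K\ \max_{\text{chords }I\text{ of }K}\Psi(1_I).$$

For $\ell<j\le2\ell$, let $R$ be the cell $K$ enlarged by $j$ on each side. Let $u_{K,j}$ be the indicator of the perimeter of $R$. We show that

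$$\mathcal D_{\ell/2}\le C\mathcal D_\ell,\qquad \mathcal D_\ell\le C\sum_K\Psi(u_{K,j}),\qquad \mathcal D_L\le C\kappa L^2. \tag{3.4}$$

The first inequality follows from Eq. (3.3), because each chord lies in a chord of the parent cell.

For the second, fix a chord $I$ and define

$$k(y)=\min\{6\ell-|\sigma(y)-\sigma_0|,\ 6\,{\rm dist}(y,\text{perimeter of }R)\}$$

on $R$, with $k=0$ elsewhere. This function is integer valued. On $R$ it is nonnegative and concave, and it has a ridge along $I$. Hence $-\Delta k=v^+-v^-$, where

$$v^+\ge1_I,\qquad 0\le v^-\le6u_{K,j},\qquad |v^+|=|v^-|.$$

Since $k$ is integer valued, $\Psi(v^+)=\Psi(v^-)$. Applying Eq. (3.3) twice gives $\Psi(1_I)\le C\Psi(u_{K,j})$.

For the third, use $k=\min\{12L-|\sigma-\sigma_0|,\,4\,{\rm dist}(\cdot,\partial\Lambda)\}$. Now $v=-\Delta k$ dominates $1_I$ throughout $\Lambda$, has mass $O(L)$, and satisfies $\psi(v)=0$.

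### C. Hierarchical decomposition

We use the hierarchical basis of piecewise linear elements [11]. For a site $z\in[0,L]^2$, let $r_z$ be the largest power of two, at most $L$, that divides both its coordinates. Define the integer-valued tent

$$t_z(z+y)=\big(r_z-\max\{|y_1|,|y_2|,|y_1-y_2|\}\big)_+ .$$

Successive linear interpolation expands any function on $[0,L]^2$ as $q=\sum_zc_z(q)t_z$. At the four corners $c_z=q(z)/L$. At other sites, with $r=r_z$,

$$c_z(q)=\frac{2q(z)-q(z+re)-q(z-re)}{2r},$$

where $e\in\{(1,0),(0,1),(1,1)\}$ is chosen so that $z\pm re\in2r\mathbb Z^2$. The integers $Q_z(n)=\langle n,t_z\rangle$ therefore all vanish only when $n=0$.

Write $G$ as the potential kernel plus a harmonic correction. Its unit second differences at a site of $[0,L]^2$, summed in modulus over the other argument, are then at most $C\log L$. A second difference of spacing $r$ is a sum of $r^2$ unit ones. Hence $\sum_y|c_z(G(\cdot,y))|\le Cr_z\log L$, and this also holds at the corners. Since $Gn(y)=\sum_zQ_z(n)c_z(G(\cdot,y))$, we obtain

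$$|Gn|\le C\log L\sum_zr_z|Q_z(n)|. \tag{3.5}$$

Next we bound the Fourier weight on which $Q_z$ is large. The source $\Delta t_z$ is bounded by 4, and is supported on the twelve edges $b$ of the triangular mesh of spacing $r_z$ that make up the tent. For $0<a\le1$, apply Eq. (3.3) to $\lfloor1/a\rfloor$ copies of the positive part of $a\Delta t_z$, and then to the negative part. With the triangle inequality this gives

$$\psi(a\Delta t_z)\le aJ_z,\qquad J_z=C\sum_b\Psi(1_b).$$

For $r\le\ell$, each cell contains $O(\ell/r)$ chords of the mesh of spacing $r$. The edges along a chord cover it at most twice, and each edge belongs to a bounded number of tents of level $r$. Equation (3.3) thus yields

$$\sum_{z:\,r_z=r}J_z\le C(\ell/r)\,\mathcal D_\ell . \tag{3.6}$$

The mean of $4\sin^2(\pi a'Q)$ over $0\le a'\le a$ is at least 1 when $|Q|\ge1/a$. As $Q_z$ is an integer, it follows that for every $a>0$

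$$\sum_{n:\,|Q_z(n)|\ge1/a}S(n)\le\min(a,1)J_z. \tag{3.7}$$

Integrating this tail bound, we find for $s\ge1/L$ that

$$\sum_nS(n)\min(1,s|Q_z|)\le J_z\int_0^1\min(1,s/y)\,dy\le CsJ_z\log L. \tag{3.8}$$

### D. Averaging scale by scale

We construct averages $U$ for $\ell=L,L/2,\dots,1$, starting from $U_0$. At stage $\ell$, the weight $S(n)$ will vanish unless $Q_z(n)=0$ for all $z$ with $r_z>\ell$.

Fix an amplitude $A\ge1$, and put

$$X_j(n)=\sum_K|\langle Gn,u_{K,j}\rangle|,\qquad Y_j=\sum_nS(n)\min(1,AX_j(n)).$$

For each cell, the perimeters with different $j$ are disjoint. Each site also lies in a bounded number of enlarged cells. The mean of $X_j$ over $j$ is therefore at most $C|Gn|/\ell$. By concavity of $\min(1,\cdot)$ and Eqs. (3.5), (3.8) and (3.6), some $j$ satisfies

$$Y_j\le\sum_{z:\,r_z\le\ell}\sum_nS(n)\min\Big(1,\ CA\frac{r_z}{\ell}|Q_z|\log L\Big)\le CA\log^3L\ \mathcal D_\ell(U). \tag{3.9}$$

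Fix this $j$. Average $U$ over the shifts $\sum_KT_KGu_{K,j}$, where the $T_K$ are independent Cauchy variables with $Ee^{2\pi iaT_K}=e^{-A|a|}$. This multiplies $S(n)$ by $e^{-2AX_j(n)}$, so it lowers the variance by at most $2Y_j$. Since $y^2e^{-2y}\le\min(1,y)$ for $y\ge0$, the new function has

$$\sum_K\psi(u_{K,j})\le4\pi^2Y_j/A^2. \tag{3.10}$$

Next average over the shifts $at_z$, with $a$ uniform in $[0,1]$, for each $z$ with $r_z=\ell$. This removes every mode in which one of these $Q_z$ is nonzero. By Eqs. (3.6) and (3.7), it lowers the variance by at most $C\mathcal D_\ell(U)$. Call the result $U'$; it starts the next stage.

Equations (3.4), (3.9) and (3.10) give

$$\mathcal D_{\ell/2}(U')\le C_1\kappa L^2+C_1A^{-1}\log^3L\ \mathcal D_\ell(U).$$

Choose $A=2C_1\log^3L$. Then $\mathcal D_\ell\le C\kappa L^2$ at every stage, so each stage removes a variance of at most $C\kappa L^2\log^6L$. After the last stage the function is constant. Summing over the stages,

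$${\rm Var}\,e^{\lambda M}\le\lambda^2V\,Ee^{2\lambda M},\qquad V=CL^2\log^7L.$$

The rest is the Aida-Stroock iteration [12]. Take $EM=0$. The last inequality reads $Ee^{2\lambda M}\le(1-\lambda^2V)^{-1}(Ee^{\lambda M})^2$. Repeatedly halving $\lambda$, starting from $\lambda=(2V)^{-1/2}$, gives $Ee^{2\lambda M}\le e^2$. This bounds the upper tail. The function $-M(-\beta)$ also satisfies Eq. (3.1), which bounds the lower tail and proves Eq. (3.2).

## IV. Finite-size effects and polarization: upper bounds

### A. Minimal configurations in a box

We first show that a minimal configuration follows any prescribed shape to within $\delta_\ell$. *There are $F_c$ and $C_0$ such that, for a box $B$ of side $\ell$, any nonrandom function $b$ on $B\cup\partial B$, and $t\ge C_0$,*

$$\Pr\Big(\max_B\big|\varphi^B[b,F_c-\Delta b]-b\big|>t\delta_\ell\Big)\le C\exp(-ct\log^{3/2}\ell). \tag{4.1}$$

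Take $B=\{1,\dots,\ell-1\}^2$, and write $\varphi_\ell=\varphi^B[0,0]$, $m_\ell=E\varphi_\ell$ and $\tau_\ell=\tau_B$. Let $v\ge0$ be a source on the larger square $\Lambda$ of Sec. III. Equation (2.1) and comparison give

$$\varphi^B_{\beta-Gv}[0,0]=\varphi^B_\beta[Gv,v]-Gv\ge\varphi^B_\beta[0,0]-C|v|\log\ell .$$

Thus Eq. (3.2) applies to $\varphi_\ell(x)/(C\log\ell)$. A union bound over $x$ shows that $\max|\varphi_\ell-m_\ell|$ has the tail in Eq. (4.1), and in particular has mean $O(\delta_\ell)$. By Eq. (2.2), it remains to prove that $m_\ell=-F_c\tau_\ell+O(\delta_\ell)$.

Put $\omega=-\Delta m_{2\ell}$. For $y\in[0,\ell]^2$, rules (b) and (c) show that on $B+y$ the function $\varphi_{2\ell}$ differs from $\varphi^{B+y}[m_{2\ell},0]$ by at most $\max|\varphi_{2\ell}-m_{2\ell}|+1$. Taking means and using Eq. (2.2), we get

$$G_B\big[\omega(\cdot+y)\big]=m_\ell+O(\delta_\ell). \tag{4.2}$$

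Let $T=\sum_x\tau_\ell(x)$, which is of order $\ell^4$, and define $F_\ell=-T^{-1}\sum_xm_\ell(x)$. Summing Eq. (4.2) over sites gives

$$T^{-1}\sum_x\tau_\ell(x)\,\omega(x+y)=-F_\ell+O(\delta_\ell/\ell^2).$$

Now average Eq. (4.2) over $y$ with weights $\tau_\ell(y)/T$. The averaged source is exactly the expression just estimated, so $m_\ell=-F_\ell\tau_\ell+O(\delta_\ell)$.

Apply this at scale $2\ell$. The left side of Eq. (4.2) is $m_{2\ell}$ minus its harmonic extension, and hence equals $-F_{2\ell}\tau_\ell+O(\delta_\ell)$. Therefore $|F_{2\ell}-F_\ell|\le C\delta_\ell/\ell^2$. These differences are summable, so $F_\ell$ has a limit $F_c$ with $|F_\ell-F_c|\le C\delta_\ell/\ell^2$. This proves Eq. (4.1).

### B. Threshold field distribution

On a torus of any large side $L$, take $L/4<\ell\le L/2$. Put $\varepsilon=C\delta_\ell/\ell^2$ with $C$ large. By Eq. (4.1), outside a negligible event every site $x$ satisfies

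$$\varphi^{B_\ell(x)}[0,F_c-\varepsilon](x)<0,\qquad \varphi^{B_\ell(x)}[0,F_c+\varepsilon](x)>1.$$

The first inequality gives $F_T\ge F_c-\varepsilon$ by gluing. If there were a supersolution at $F_c+\varepsilon$, an integer shift would put its minimum in $[0,1)$. By comparison, the second inequality would then fail at the minimizing site.

Hence, outside a negligible event,

$$|F_T-F_c|\le C\log^6L/L. \tag{4.3}$$

As $F_T$ is bounded, the upper bounds in Eq. (1.2) follow.

### C. Width at threshold

We need a Harnack inequality. *Fix $K_0$ and a box $B=B_\ell(x_0)$. Outside a negligible event, the following holds for all $F$ with $|F-F_c|\le K_0\delta_\ell/\ell^2$. If $w$ is minimal on $B$ at field $F$, and $u\ge\max(w,0)$ is a supersolution at $F$, then*

$$u\ge c\min\{w(x_0),\ell^3\}-C\delta_\ell\qquad\text{on the central square.} \tag{4.4}$$

The proof adapts Serrin's planar argument [13]. For nonrandom $b$, Eq. (4.1) shows that the two functions $\varphi^B[b,F_c-\Delta b\pm K_0\delta_\ell/\ell^2]$ are within $C\delta_\ell$ of $b$, outside a negligible event. Rules (a) to (c) then give, on *every* set $D\subset B$ where $\Delta b=0$,

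$$\min_D(u-b)\ge\min_{\partial D}(u-b)-C\delta_\ell,\qquad \max_D(w-b)\le\max_{\partial D}(w-b)+C\delta_\ell. \tag{4.5}$$

Only $O(\log\ell)$ functions $b$ will be used.

Put $x_0=0$ and $r=\ell/16$, and take $C_2$ large. Consider the component of the origin in $\{w>w(0)-C_2\delta_\ell\}$. By Eq. (4.5) with $b=0$, it must reach distance $r$. Let $A$ be the largest power of two not exceeding $\min\{w(0)-C_2\delta_\ell,\ell^3\}$. If this minimum is less than 1, there is nothing to prove. After a rotation, there is a path crossing $[-r,r]\times[0,r]$ from bottom to top along which $u\ge A$.

Take the harmonic function

$$b(y)=A\big[e^{-\alpha(y_1+2r)}\sin(\pi y_2/r)-e^{-6\alpha r}\big],\qquad \cosh\alpha=2-\cos(\pi/r).$$

Let $D$ be the part of $(-2r,4r)\times(0,r)$ to the right of the path. We have $b\le A$ on the path and $b\le0$ on the rest of $\partial D$. Since $\alpha r\to\pi$, Eq. (4.5) gives $u\ge c_1A-C\delta_\ell$ on $\Gamma=[2r,3r]\times[r/4,3r/4]$.

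Finally, let $b$ equal $c_1A$ on $\Gamma$, vanish on $\partial B$, and be harmonic in between. A random walk from the central square hits $\Gamma$ before $\partial B$ with probability bounded below. Hence $b\ge cA$ there, and Eq. (4.5) gives Eq. (4.4).

On the torus, take $u=w=u^{F_T}$ and $L/4<\ell\le L/2$. This is allowed by Sec. II B and Eq. (4.3). A bounded number of applications of Eq. (4.4) leads from the maximum of $u$ to its minimum, which is less than 1. Thus $W_T\le C\delta_L$ outside a negligible event. The upper bounds in Eq. (1.3) follow.

### D. Polarization of the infinite system

On the nested boxes $B_\ell(0)$, define

$$b_\ell(y)=C_0\delta_\ell\big(2+200|y|^2/\ell^2\big),\qquad \Theta_\ell=\varphi^{B_\ell(0)}[b_\ell,F_c-\Delta b_\ell].$$

Let $\ell_*$ be the first large scale such that $\Delta b_\ell\le f$ and $|\Theta_\ell-b_\ell|\le C_0\delta_\ell$ for all $\ell\ge\ell_*$.

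For these scales $\Theta_\ell\ge C_0\delta_\ell$, which tends to infinity. Using $\delta_{2\ell}\le3\delta_\ell$, we also have $\Theta_\ell>\Theta_{2\ell}$ on $\partial B_\ell(0)$. The minimum of the $\Theta_\ell$ over $\ell\ge\ell_*$ is therefore attained, at each site, by a box containing that site. It is a nonnegative supersolution on $\mathbb Z^2$ at field $F_c-f$, so

$$u^{F_c-f}_0\le3C_0\delta_{\ell_*}.$$

The condition $\Delta b_\ell\le f$ holds from a scale $\ell(f)$ of order $f^{-1}\log^6(1/f)$. By Eq. (4.1), $E\delta_{\ell_*}\le\delta_{\ell(f)}+\sum_\ell\delta_{2\ell}\epsilon_\ell$. This is the upper bound in Eq. (1.4).

For $F>F_c$, comparison gives $u_0^F\ge\varphi^{B_\ell(0)}[0,F](0)$. The right side tends to infinity almost surely, by Eq. (4.1), so $P(F)=\infty$.

## V. Rare regions and lower bounds

A region in which the preferred phases are aligned pins more strongly than a typical region. Such regions have a small but fixed density, and their number in a sample of side $\ell$ fluctuates by order $\ell$. We show that each of them has a definite effect, so that these fluctuations cannot cancel.

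### A. The advantage of aligned phases

Let $p(s_0)=-p_*$ be the minimum of $p$. We first check that

$$\mu\equiv p_*-F_c>0. \tag{5.1}$$

For a threshold configuration $w$ on the torus, put $d_y=p(w_y-\beta_y)+p_*\ge0$. Then $\Delta w_y=p_*-F_T-d_y$, so the spatial mean of $d$ is $p_*-F_T$. Hence $\mu\ge0$.

If $\mu=0$, this mean tends to zero in probability. At all but a vanishing fraction of sites, $\Delta w$ is then small, and $w-\beta$ is close to $s_0$ modulo 1 at the site and its neighbors. It follows that $\Delta\beta_y$ is close to an integer at nearly all sites. This is impossible, since each $\Delta\beta_y$ is uniform modulo 1.

### B. Local flatness

We next show that a minimal configuration is nearly affine near most sites. The argument is a large-scale regularity iteration in the manner of Avellaneda and Lin [14].

Fix a site $x$, and abbreviate $B_s=B_s(x)$ and $H_s=H_{B_s}$. Let $\mathcal G_s$ be the event that

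$$\big|\varphi^{B_s}[b,F]-H_sb\big|\le s^{5/3}$$

for all $F$ with $|F-F_c|\le s^{-1/2}$, and for all $b$ bounded by $C_3s^2$ with Lipschitz constant $C_3s$. Here $C_3$ is a large constant. This event depends only on the phases in $B_s$.

These boundary data can be approximated to within $s^{5/3}/10$ by $\exp(Cs^{1/3}\log s)$ functions. Apply Eqs. (4.1) and (2.2) to each of them at the two extreme fields, with error $s^{5/3}/2$. Each application fails with probability at most $C\exp(-cs^{2/3}/\log^{9/2}s)$. Rules (a) and (c) handle the remaining data and fields, so

$$\Pr(\mathcal G_s^c)\le Ce^{-\sqrt s}. \tag{5.2}$$

*Let $w$ be minimal on $B_{\ell_0}$ at a field with $|F-F_c|\le\ell_0^{-1/2}$, and let its width be at most $\ell_0^{5/3}$. Suppose that $\mathcal G_s$ holds for $2r\le s<\ell_0$, with $r$ large. Then some integer-valued affine function $k$ satisfies*

$$0\le w-k\le Cr^{5/3}\qquad\text{on }B_r\cup\partial B_r. \tag{5.3}$$

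We prove by descending induction that $|w-H_sw|\le s^{5/3}$ on $B_s$. This is clear for $s=\ell_0$. Suppose that it holds at all scales $t\ge s$.

Each difference $H_tw-H_{2t}w$ is harmonic in $B_t$ and is $O(t^{5/3})$. Its second differences on $B_{3s/4}$ are therefore $O(t^{-1/3})$, and those of $H_{\ell_0}w$ are $O(\ell_0^{-1/3})$. Summing over $t$ shows that $w$ is within $Cs^{5/3}$ of an affine function $k$ on $B_{3s/4}$. Rounding the coefficients of $k$ to integers costs only $O(s)$.

Since $\Delta w$ is bounded, $w-k$ has Lipschitz constant $O(s)$ on $B_{s/2}\cup\partial B_{s/2}$. The event $\mathcal G_{s/2}$ and rule (c) now give the next step of the induction. At $s=2r$ we obtain Eq. (5.3), after lowering $k$ by an integer.

### C. Effect of one aligned region

We treat two observables together. Each depends on the phases and on an added field $v$, and we write $Z=Z(\beta)=Z(\beta,0)$. Put $\ell_0=\ell/16$.

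*Torus.* Take $L/2<\ell\le L$. Let $Z(\beta,v)$ be $-L^2$ times the largest $F$ for which a supersolution exists at field $F+v$. Let $w=u^{F_T}$ and $F=F_T$. Every site $x$ is admissible.

*Box.* Take $F=F_c-1/\ell$ and $B=B_\ell(0)$. Let $Z(\beta,v)$ be the maximum of $\varphi^B_\beta[0,F+v]$ over the central square, and let $w=\varphi^B_\beta[0,F]$. Sites with $5\ell/16\le\|x\|\le7\ell/16$ are admissible.

In both cases $Z$ increases with $v$. For $x$ admissible and $v$ supported in $B_{\ell_0}(x)$, there is a nonrandom shift $q_v$ such that

$$c|v^+|-C|v^-|\le Z(\beta,v)-Z(\beta-q_v)\le C|v^+|-c|v^-|, \tag{5.4}$$

where $v^\pm$ are the positive and negative parts of $v$. On the torus, solve $-\Delta q_v=v-L^{-2}\sum v$; the middle expression is then exactly $\sum v$. In the box, take $q_v=G_Bv$ and use Eq. (2.1).

By Sec. IV, the hypotheses on $w$ and $F$ preceding Eq. (5.3) hold outside a negligible event.

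Choose $\eta$ so small that $p\le-p_*+\mu/4$ within distance $\eta$ of $s_0$. Form $\beta^\flat$ by replacing the phases in $B_r(x)$ by independent ones, uniform within $\eta$ of $-s_0$. For a small constant $\theta$, put $j=\lfloor(1/2-\theta)r\rfloor$. When Eq. (5.3) holds, define

$$w'(y)=\min\Big\{w(y),\ k(y)+\sum_{i=1,2}(|y_i-x_i|-j)_+^2\Big\}$$

on $B_r(x)\cup\partial B_r(x)$, and $w'=w$ elsewhere. For large $r$ we have $w'=w$ on $\partial B_r(x)$, since $(\theta r)^2$ exceeds $Cr^{5/3}$.

Where $\|y-x\|<j$, we have $w'=k$ and $\Delta w'=0$. On the remaining collar of $B_r(x)$, we have $\Delta w'\le C$. Also $F\le F_c+\mu/4$ for large $\ell$. Thus $w'\le w$ is a supersolution for $\beta^\flat$ at field $F+v$, where $v=\mu/2$ on the inner square, $v=-C$ on the collar, and $v=0$ elsewhere. Consequently,

$$Z(\beta^\flat,v)\le Z(\beta)\qquad\text{whenever Eq. (5.3) holds.} \tag{5.5}$$

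The collar has $O(\theta r^2)$ sites. Fixing $\theta$ small, Eq. (5.4) gives, for all phases,

$$Z(\beta^\flat-q_v)\le Z(\beta^\flat,v)-c_2r^2. \tag{5.6}$$

Let $\mathcal P_x$ be the event that $\beta+q_v$ is within $\eta$ of $-s_0$ throughout $B_r(x)$. The law of $\beta^\flat-q_v$ is that of $\beta$ conditioned on $\mathcal P_x$.

We must also control the effect of the replacement when $w$ is not flat. Let $\beta^*$ be $\beta$ with the phases in $B_s(x)$ resampled, where $s\ge2r$. Changing one phase changes one force by at most $2\bar p$, so

$$Z(\beta^\flat,v)\le Z(\beta^*,C1_{B_s}),\qquad Z(\beta)\ge Z(\beta^*,-C1_{B_s}).$$

Both right sides are independent of $\mathcal G_s$. Take the smooth step $\phi(z)=[1+e^{-(z-t)/\sqrt\ell}]^{-1}$. Equations (5.4) and (5.5) give

$$E\phi(Z(\beta^\flat,v))\le E\phi(Z)+\sum_{2r\le s<\ell_0}\Pr(\mathcal G_s^c)\,E\big[\phi(Z+Cs^2)-\phi(Z-Cs^2)\big]+\epsilon_\ell .$$

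We have $\phi'(z+a)\le e^{|a|/\sqrt\ell}\phi'(z)$. By Eq. (5.2), the terms with $s\le\ell^{1/4}$ therefore sum to at most $CE\phi'(Z)$, with $C$ independent of $r$. The remaining terms are $O(\epsilon_\ell)$.

Apply this bound with $t$ shifted by $c_2r^2$, and use Eq. (5.6). For $r$ a sufficiently large constant, the gain of order $r^2E\phi'(Z)$ exceeds the error. Hence, for all large $\ell$, uniformly in $t$,

$$E[\phi(Z)\mid\mathcal P_x]\le E\phi(Z)-E\phi'(Z)+\epsilon_\ell. \tag{5.7}$$

### D. Sample-to-sample fluctuations

Choose $N$ admissible sites with disjoint boxes $B_r(x)$, with $N$ of order $\ell^2$. The events $\mathcal P_x$ are independent and have a fixed positive probability. Put

$$\Sigma=\sum_x\big(\Pr\mathcal P_x-1_{\mathcal P_x}\big),\qquad m(t)=E\phi(Z),$$

so that $-m'(t)=E\phi'(Z)$. Equation (5.7) gives $E[\phi(Z)\Sigma]\ge c\ell^2(-m'-\epsilon_\ell)$.

In the other direction we use the level-one inequality [15]. The inequalities of Jensen and Hoeffding give

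$$\exp\big(aE[\phi(Z)\Sigma]/m\big)\le e^{Na^2/8}/m\qquad(a>0).$$

Optimizing over $a$ yields $E[\phi(Z)\Sigma]\le m\sqrt{N\log(1/m)}$. Therefore

$$-m'(t)\le\frac C\ell\,m\sqrt{\log(e/m)}+\epsilon_\ell. \tag{5.8}$$

On the torus this implies $\Pr(|Z-t|\le\sqrt\ell)\le C\ell^{-1/2}$ for every $t$. No interval of length $c\ell$ can then contain $Z=-L^2F_T$ with probability above one half. This proves $\Delta F_T\ge c/L$ and completes Eq. (1.2).

### E. Polarization

Consider a torus of side $n\ell$, with $n=\lceil\log^7\ell\rceil$. Cover it by the central squares of $4n^2$ boxes of side $\ell$. If each $\varphi^B[0,F_c+1/\ell]$ were negative on its central square, gluing would give $F_T\ge F_c+1/\ell$. By Eq. (4.3), this has negligible probability. So, in a single box, negativity fails with probability at least $1/(8n^2)$.

By Eq. (2.2), lowering the field to $F_c-1/\ell$ lowers this configuration, in law, by at most $C\ell$. The box observable therefore satisfies $\Pr(Z\ge-C\ell)\ge c\log^{-14}\ell$.

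While $m\ge1/\ell$, Eq. (5.8) says that $\sqrt{\log(e/m)}$ has derivative at most $C/\ell$. Integrating from $t=-C\ell$ to $t=2\ell$ increases it by only a constant. Since $m(2\ell)\le\Pr(Z\ge\ell)+e^{-\sqrt\ell}$, we obtain, for large $\ell$,

$$\Pr(Z\ge\ell)\ge\log^{-15}\ell. \tag{5.9}$$

Let $u$ be any nonnegative supersolution at a field at least $F_c-1/\ell$. By comparison, $u\ge w$ in $B$. When $Z\ge\ell$, apply Eq. (4.4) at a maximizing site, on a scale $\ell'$ of order $\ell/\log^7\ell$. This is legitimate because, outside a negligible event, Eq. (4.4) holds at all sites simultaneously.

As $\delta_{\ell'}=o(\ell)$, we find $u\ge c\ell$ on a square of side $\ell'/2$. By Eq. (5.9), the mean of $u$ over $B$ has expectation at least $c\ell\log^{-30}\ell$.

For the infinite system, take $u=u^{F_c-f}$ and $1/(2f)<\ell\le1/f$. Translation invariance gives the lower bound in Eq. (1.4).

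For the torus, take $u=u^{F_T}$ and $\ell$ of order $cL/\log^6L$. Equation (4.3) ensures that $F_T\ge F_c-1/\ell$ outside a negligible event. We obtain $EP_T\ge cL\log^{-36}L$. Since $W_T\ge P_T-1$, this completes Eq. (1.3).

## VI. Discussion

We have shown that the two-dimensional CDW has $\nu_T=1$, $\rho=1$ and $\gamma=2$. These values satisfy the relation $\nu=(\gamma-1)/\rho$ used in Ref. [1], and they saturate the bound $\nu\ge2/d$.

### A. Comparison with related models

The exponents coincide with those of the random friction model discussed in Ref. [1], and with the automaton simulations of Ref. [3]. The lower central values of $\gamma$ and $\rho$ measured for the cosine model had left room for a different answer. Equations (1.3) and (1.4) exclude that possibility for a flat initial state.

The shape of the pinning force enters the proofs only through constants and through Eq. (5.1). The three exponents are therefore universal over the whole class considered.

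### B. Open questions

Our bounds determine $\gamma$ through the polarization. They do not give pointwise asymptotics for its derivative, nor do they identify the cutoff in the avalanche size distribution.

The two-dimensional simulations of Ref. [1] measured the polarization from the negative threshold configuration, which is itself rough. Our upper bound at threshold covers that history, since the width bound applies at both thresholds. Our lower bounds on the polarization are for a flat start.

We have not removed the logarithms, and the question raised in Ref. [1] of whether the threshold distribution is Gaussian is not answered here. The argument is also special to $d=2$, where the mass $\ell^{d-1}$ of an integer ridge matches the expected fluctuation $\ell^{d/2}$. Reaching $\nu_T=2/3$ in three dimensions will require a further idea.
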